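\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\Bbbk}
\newcommand{\La}{\Lambda}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\tPi}{\widetilde{\Pi}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ch}{Ch}
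\DeclareMathOperator{\Conj}{Conj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cok}{Cok}

\begin{document}

\title[The equivariant main conjecture at the prime 2]{The equivariant main conjecture at the prime 2\\ and the Birch--Tate formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L/K$ be a Galois extension of totally real fields, with $L$ finite over the cyclotomic $\Z_2$-extension of the number field $K$. We prove the existence form of the 2-adic equivariant main conjecture for $L/K$, with no hypothesis on the Galois group or on $\mu$-invariants. Hyperelementary induction and division by a central involution leave an obstruction in Tate cohomology, which we remove by allowing auxiliary ramification. The same auxiliary primes derive the abelian case from the Brumer--Stark theorem. In particular, the Birch--Tate conjecture holds for every totally real field, its 2-primary part included.
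\end{abstract}

\maketitle

\section{Introduction}

The theorem below expresses all the 2-adic Artin $L$-functions of a totally real tower through one class in $K_1$. Throughout, $K$ is a totally real number field of degree $d$, and $K_\infty$ is its cyclotomic $\Z_2$-extension. A Galois extension $L/K$ is \textbf{admissible} if $L$ is a totally real finite extension of $K_\infty$. The remaining notation is fixed in Section \ref{Sec_Notation}.

\begin{thm}\label{Thm_Main}
Let $L/K$ be admissible with Galois group $G$. Let $S$ be a finite set of finite primes of $K$ containing those that ramify in $L$. Then there exists $\Theta\in K_1(\cQ(G))$ such that
\[
\partial\Theta=\mho_S \quad\text{and}\quad \Det\Theta=\cL_S .
\]
\end{thm}

\begin{cor}\label{Cor_BT}
Let $K$ be any totally real number field, and write $w_2(K):=|H^0(K,\Q/\Z(2))|$. Then
\[
|K_2(\cO_K)|=w_2(K)\,|\zeta_K(-1)|.
\]
Moreover, for all even $k\ge2$,
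\[
|\zeta_K(1-k)|=2^d\,\frac{|K_{2k-2}(\cO_K)|}{|K_{2k-1}(\cO_K)|}.
\]
\end{cor}

The first formula is the conjecture of Birch and Tate. The second is Lichtenbaum's conjecture, with the power of 2 found by Rognes--Weibel \cite{RogW}. Their odd parts are known, so the content of the corollary is at the prime 2.

\begin{rem}
We do not prove that $\Theta$ is unique. That is a question about the kernel of $\Det$; for odd primes, see \cite{RW4}.
\end{rem}

\subsection{Background}

For odd $p$, the classical main conjecture for totally real fields is a theorem of Wiles \cite{Wi1}. Ritter--Weiss \cite{RW1} formulated the equivariant refinement. It was proven under the hypothesis $\mu=0$ by Ritter--Weiss \cite{RW3} and by Kakde \cite{Ka}. Johnston--Nickel \cite{JN} removed that hypothesis for groups with abelian Sylow $p$-subgroup, using the work of Dasgupta--Kakde \cite{DK}.

For $p=2$, the classical main conjecture is known for abelian number fields, by Wiles \cite{Wi1} and Greither \cite{Gr}. Kolster \cite{Ko} showed that it implies the 2-part of the Birch--Tate formula. This gives Corollary \ref{Cor_BT} when $K/\Q$ is abelian \cite{RogW}. The equivariant conjecture at 2, with the normalization used here, was studied by Roblot--Weiss \cite{RobW}, who tested it numerically for dihedral extensions of $\Q$ of degree 8.

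The deep input to this paper is the proof of the Brumer--Stark conjecture over $\Z$ by Dasgupta--Kakde--Silliman--Wang \cite{DKSW}. That paper and \cite{DKS} contain finer results at $s=0$ for abelian extensions, which should give another route to the abelian case of Theorem \ref{Thm_Main}, and so to Corollary \ref{Cor_BT}. We know of no published derivation. Here we use only the annihilation of class groups.

\subsection{Modules and determinants}\label{Sec_Notation}

Write $\cN$ for the 2-adic cyclotomic character, and $\Gamma:=\Gal(\Q_\infty/\Q)$. Even powers of $\cN$ are characters of $\Gamma$. The map $G\to\Gamma$, $h\mapsto\bar h$, has finite kernel and open image.

Put $\La(G):=\Z_2[[G]]$, and choose a central open subgroup $\Gamma_0\cong\Z_2$ of $G$. Inverting the nonzero elements of $\La(\Gamma_0)$ gives the total ring of fractions $\cQ(G)$. Inverting only those not divisible by 2 gives a subring $\La_\bullet(G)$. There is a localization sequence
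\[
K_1(\La(G))\longrightarrow K_1(\cQ(G))\xrightarrow{\ \partial\ }K_0(\La(G),\cQ(G)),
\]
where $\partial$ sends an integral matrix to the class of its cokernel.

First, we describe the algebraic side. Let $\tPi=\tPi_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$ and $\infty$. Let $\Pi=\Pi_S$ be the Galois group of its maximal \emph{totally real} subextension. Let $X$ be the maximal abelian pro-2 quotient of $\Pi_L:=\Ker(\Pi\to G)$. Let $Y$ be the module of $\Pi_L$-coinvariants of the augmentation ideal of $\Z_2[[\Pi]]$. There is an exact sequence of left modules
\[
0\longrightarrow X\longrightarrow Y\longrightarrow\La(G)\longrightarrow\Z_2\longrightarrow0 .
\]

\begin{defn}
Choose $\gamma\in G$ of infinite order and a lift $g\in\Pi$. Define
\[
W=W_S:=Y/\La(G)(g-1),\qquad \mho_S:=[W]-[\La(G)/\La(G)(\gamma-1)].
\]
\end{defn}

By Section \ref{Sec_Defect}, this is a well-defined element of $K_0(\La(G),\cQ(G))$.

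Next, we describe the analytic side. Fix embeddings of $\overline\Q$ in $\mathbb C$ and in $\overline\Q_2$. Let $\Ch(G)$ be the ring of virtual characters with open kernel, and let $\mathcal E$ be the field $\overline\Q_2\otimes_{\Q_2}\cQ(\Gamma)$. If $\rho$ has character $\chi$, then $h\mapsto\rho(h)\bar h$ extends to a representation of $\cQ(G)$ over $\mathcal E$. Its determinant defines
\[
\Det:K_1(\cQ(G))\longrightarrow\Hom(\Ch(G),\mathcal E^\times).
\]

\begin{defn}
The \textbf{normalized $L$-function} $\cL_S\in\Hom(\Ch(G),\mathcal E^\times)$ is characterized by
\[
\cN^k(\cL_S(\chi))=2^{-d\chi(1)}L_S(1-k,\chi)\qquad\text{for all even }k\ge2 .
\]
Here $L_S$ is the Artin $L$-function without the Euler factors at $S$. Existence follows from \cite{DR} and Brauer induction.
\end{defn}

Let $U\le G$ be open, and let $x$ be an $e\times e$ matrix over $\cQ(G)$. Write $x_U$ for the determinant of right multiplication by $x$ on $\cQ(U^\ab)\otimes_{\cQ(U)}\cQ(G)^e$. If $x$ is invertible, then $\Det(x_U)(\eta)=\Det(x)(\Ind\eta)$ for every linear character $\eta$ of $U$. We use the same notation for finite groups.

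Suppose $A$ is an abelian normal open subgroup of $G$. For a family $x=(x_U)$, put
\[
\cW(x):=\sum_{A\le U\le G}\mu(U/A)\,\ver_U^A(x_U).
\]
Here $\mu$ is the M\"obius function of the subgroup lattice, and $\ver_U^A$ is the ring map induced by the transfer $U^\ab\to A$. We write $\tr$ for the sum over the conjugation action of $G/A$.

\subsection{Tools}\label{Sec_Tools}

Besides class field theory and Galois duality \cite{NSW}, the proof of Theorem \ref{Thm_Main} uses the following results.

\begin{enumerate}
\item[(T1)] The module $X$ is finitely generated and torsion \cite[\S11.3]{NSW}. The group $\Pi$ has cohomological 2-dimension at most 2, and its open subgroups have Euler characteristic zero with coefficients in $\F_2$. If $\Sigma$ is a finite set of finite primes outside $S$, then the maximal pro-2 quotient of $\Ker(\Pi_{S\cup\Sigma}\to\Pi_S)$ is the free product of the inertia groups $\Z_2(1)$ above $\Sigma$ (Schmidt \cite{Sch}; see \cite[\S10.6]{NSW}).

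\item[(T2)] For each open $U\le G$, there is $\lambda_U\in\cQ(U^\ab)^\times$ with $\Det(\lambda_U)(\eta)=\cL_S(\Ind\eta)$ for all linear $\eta$. It satisfies $(1-h)\lambda_U\in\La(U^\ab)$ for all $h\in U$. If $\chi$ is totally odd of finite order and $\chi\cN$ factors through $G$, then $\chi\cN(\lambda_G)=2^{-d}L_S(0,\chi)$ (Deligne--Ribet \cite{DR}; see \cite[Proposition 2]{RW2}).

\item[(T3)] If $G/A$ is a 2-group, then $\cW(\lambda)\in\tr\La_\bullet(A)$. This is the theorem of Ritter--Weiss \cite{RW2}, which is stated for every prime and with our normalization. Their sum, projected to $\La(A)$, is $(1-h)\cW(\lambda)$ for a $G$-invariant $h\in A$ of infinite order, and $1-h$ is a unit of $\La_\bullet(A)$.

\item[(T4)] Let $H/K$ be a finite abelian CM extension, unramified outside $S$ and $\infty$. Put $\theta:=\sum_\sigma\zeta_S(0,\sigma)\sigma^{-1}$, where the $\zeta_S(s,\sigma)$ are the partial zeta functions. If $\alpha\in\Z[\Gal(H/K)]$ annihilates the roots of unity of $H$, then $\alpha\theta$ is integral and annihilates the class group of $H$ \cite{DKSW}.

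\item[(T5)] Let $O$ be a finite unramified extension of $\Z_2$, with Frobenius $\mathrm{Fr}$, and let $P$ be a finite 2-group. On $O[\frac12][\Conj P]$, the vector space with basis the conjugacy classes, define $\Phi(\sum a_h[h]):=\sum\mathrm{Fr}(a_h)[h^2]$. For $u\in\Det(O[P]^\times)$, define $\log u$ in this space by $\chi(\log u)=\log u(\chi)$. Then $(1-\Phi/2)\log$ maps $\Det(O[P]^\times)$ into $O[\Conj P]$, and its image contains the kernel of $O[\Conj P]\to O[P^\ab]$. The torsion elements of $\Det(O[P]^\times)$ are the $\Det(\xi h)$, with $\xi\in O$ a root of unity and $h\in P$ (Oliver, Taylor, Wall; see \cite[Theorems 6.2, 6.6, 7.3]{Ol}).

\item[(T6)] For such $O$ and any finite group $F$, the Galois-invariant elements of $\Det(O[F]^\times)$ lie in $\Det(\Z_2[F]^\times)$ (Taylor \cite[Chapter 8]{Tay}).
\end{enumerate}

\subsection{Motivation}

The plan resembles Khan's treatment \cite{Kh} of another 2-primary obstruction, Cappell's $\mathrm{UNil}$ of a finite group ring. Khan reduces to hyperelementary subgroups by induction, splits off the odd part along cyclotomic rings, and then divides by one subgroup of order two at a time. Vanishing is decided by Tate cohomology. We apply similar steps to the obstruction to the main conjecture. Induction and central quotients were also used for odd primes in \cite{RW3,Ka,JN}, and Lemma \ref{Lem_Wall} and Proposition \ref{Prop_Central} adapt arguments of \cite{RW3}.

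In our setting the relevant Tate cohomology ring is not zero. The congruence (T3) shows only that the obstruction class is killed by a determinant, which may itself be divisible by 2. We therefore deform the presentation matrix of $W$, by allowing tame ramification, until it becomes a generic matrix. A generic determinant is not a zero divisor, and it generates the annihilator of the cokernel. The first fact removes the obstruction. The second turns (T4) into a divisibility.

Several ideas here have earlier sources. Passing from annihilators to orders through auxiliary primes is Kolyvagin's method; compare \cite{Ao}. Limits over such primes come from Taylor--Wiles \cite{TW}, and appear for $L$-functions in \cite{KN}. The calculation in Section \ref{Sec_Primes} is of the kind used for triple Massey products \cite{Sh}. Twisting to avoid trivial zeros is due to Wiles \cite{Wi2}.

\subsection{Outline of proof}

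Section \ref{Sec_Defect} defines the obstruction, and Section \ref{Sec_Induction} gives two criteria for it to vanish on a finite quotient. Section \ref{Sec_Primes} constructs the auxiliary primes. Theorem \ref{Thm_Main} is proven for abelian groups in Section \ref{Sec_Abelian} and in general at the end of Section \ref{Sec_General}. Corollary \ref{Cor_BT}, which needs only the abelian case, is deduced in Section \ref{Sec_Zeta}.

\section{Presentations, defects, and congruences}\label{Sec_Defect}

In this section, we present $W$ by a square matrix (Lemma \ref{Lem_Presentation}) and record the functoriality of the obstruction (Lemma \ref{Lem_Defect}). We also prove the algebraic counterpart of (T3) (Lemma \ref{Lem_Wall}). Write $\La=\La(G)$, and let $\varphi_q$ denote an arithmetic Frobenius at $q$.

\begin{lem}\label{Lem_Presentation}
\leavevmode
\begin{enumerate}
\item If $W$ is generated by $e$ elements, then $W\cong\La^e/\La^ef$ for an $e\times e$ matrix $f$ that is invertible over $\cQ(G)$.
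\item For a compact or discrete $\La$-module $M$, the group $\Ker(f:M^e\to M^e)=\Hom_\La(W,M)$ is the group of continuous cocycles $\Pi\to M$ that vanish at $g$.
\item For a finite set $\Sigma$ of finite primes outside $S$, there is an exact sequence
\[
0\longrightarrow\bigoplus_{q\in\Sigma}\La/\La(\varphi_q-Nq)\longrightarrow W_{S\cup\Sigma}\longrightarrow W_S\longrightarrow0 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
By (T1), the augmentation ideal of $\Z_2[[\Pi]]$ has a projective resolution of length one. Taking coinvariants gives an exact sequence
\[
0\longrightarrow H_2(\Pi_L,\Z_2)\longrightarrow P_1\longrightarrow P_0\longrightarrow Y\longrightarrow0
\]
with $P_0,P_1$ projective. Since the Euler characteristic is zero, $H_2(\Pi_L,\Z_2)$ has the same rank as $X$. So it is torsion, hence zero.

The map $\La\to Y$ given by $g-1$ is injective, since $\gamma-1$ is not a zero divisor. Thus $W$ is torsion of projective dimension at most one. The kernel $P$ of $\La^e\to W$ is then projective and becomes free of rank $e$ over $\cQ(G)$. Comparing traces over $\La(\Gamma_0)$, we see that the projective $\Z_2[G/\Gamma_0]$-module $P_{\Gamma_0}$ has the character of a free module of rank $e$. Hence it is free, and so is $P$. This proves Part (1).

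Part (2) holds because the augmentation ideal represents cocycles. Part (3) follows from the last assertion of (T1), the five-term homology sequence, and the vanishing of $H_2(\Pi_L,\Z_2)$.
\end{proof}

\begin{defn}
The \textbf{defect} of $L/K$ is the class of
\[
u:=\cL_S\cdot\Det(1-\gamma)\cdot\Det(f)^{-1}\quad\text{in}\quad\Hom(\Ch(G),\mathcal E^\times)/\Det(\La^\times).
\]
\end{defn}

We always take $e\ge1$. Multiplying a row of $f$ by a unit, we can then realize every representative of the defect.

\begin{lem}\label{Lem_Defect}
The defect is independent of $\gamma$, $g$, $f$ and $S$. It is trivial if and only if Theorem \ref{Thm_Main} holds for $L/K$. Composition with induction of characters gives the defect of $L/L^U$, for $U$ open. Composition with inflation gives the defect of $L^N/K$, for $N$ finite and normal.
\end{lem}

\begin{proof}
Since $H_2(\Pi_L,\Z_2)=0$, the complex $Y\to\La$ represents $\La\otimes^{\mathbf L}_{\Z_2[[\Pi]]}\Z_2$, and $\mho_S$ is the negative of its class. So $\mho_S$ is independent of the choices. It is compatible with restriction by Shapiro's lemma, and with quotients by base change. The function $\cL_S$ has the same compatibilities, by Artin formalism. Adding a prime $q$ to $S$ multiplies $\cL_S$ by $\Det(1-\varphi_q/Nq)$. By Lemma \ref{Lem_Presentation}(3), it adds $\partial(1-\varphi_q/Nq)$ to $\mho_S$. The assertions now follow from the localization sequence, because $\La^\times\to K_1(\La)$ is onto for the semilocal ring $\La$.
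\end{proof}

For units at odd primes, the next lemma is the M\"obius--Wall congruence \cite[Proposition 5]{RW3}. The following proof needs neither restriction.

\begin{lem}\label{Lem_Wall}
\leavevmode
\begin{enumerate}
\item Let $A$ be an abelian normal subgroup of a finite group $F$. Then $\cW(f)\in\tr\Z_2[A]$ for every square matrix $f$ over $\Z_2[F]$.
\item Let $A$ be an abelian normal open subgroup of $G$, and let $\gamma\in A$ be central in $G$ and of infinite order. Let $f$ be a square matrix over $\La(G)$, and put $x_U:=f_U/(1-\gamma)^{[G:U]}$. Then $\cW(x)\in\tr\La_\bullet(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
Adjoin central variables $t_1,t_2$, and extend $\ver_U^A$ by $t_i\mapsto t_i^{[U:A]}$. We claim that the coefficients of $\cW(w)$ lie in $\tr\Z_2[A]$, for every matrix $w$ over $\Z_2[F][[t_1,t_2]]$ with constant term 1.

By Gaussian elimination, we may assume $w$ has size one. Working degree by degree, and using that the natural numbers are dense in $\Z_2$, we see that $w$ is a limit of finite products $\prod_i(1-h_im_i)^{-1}$. Here $h_i\in F$, and $m_i$ is a nonconstant monomial. By continuity, we may assume $w$ is such a product. Then
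\[
w_U=\prod_i\ \prod_{Uy\langle h_i\rangle}(1-yh_i^{\,l}y^{-1}m_i^{\,l})^{-1},
\]
where $l$ is the length of the orbit of $Uy$ under $h_i$.

Let $\mathcal P$ be the disjoint union of the sets $A\backslash F/\langle h_i\rangle$. For $\pi=Ay\langle h_i\rangle$, put $[\pi]:=yh_i^{\,l}y^{-1}m_i^{\,l}$. Extend $[\;]$ multiplicatively to the free commutative monoid $\mathcal D$ on $\mathcal P$. It is equivariant for $F/A$. By the double coset formula for the transfer, $\ver_U^A$ sends the monomial attached to $Uy\langle h_i\rangle$ to the product of the $[\pi]$ over the corresponding $U$-orbit in $\mathcal P$. Hence
\[
\ver_U^A(w_U)=\sum_{D\in\mathcal D^{U}}[D].
\]
By M\"obius inversion, $\cW(w)$ is the sum of the $[D]$ over those $D$ with trivial stabilizer in $F/A$. This is a trace, and the claim follows.

Apply the claim to the block sum of $1+t_1f$ and $(1-t_2)^{-1}$, where $f$ has size $e$. Write $a:=[F:A]$. The coefficient of $t_1^{ea}$ is
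\[
\sum_U\mu(U/A)\,\ver_U^A(f_U)\,(1-t_2^{[U:A]})^{-[F:U]} .
\]
Setting $t_2=0$ gives Part (1). For Part (2), multiply by $(1-t_2^{a})^{a}$ to obtain a polynomial in $t_2$. Pass to the limit over the finite quotients of $G$, substitute $t_2=\gamma$, and divide by the invariant unit $(1-\gamma^a)^a$ of $\La_\bullet(A)$.
\end{proof}

\section{Hyperelementary induction for determinants}\label{Sec_Induction}

In this section, $F$ is a finite group and $u:\Ch(F)\to\overline\Z_2^{\,\times}$ is a homomorphism commuting with $\Gal(\overline\Q_2/\Q_2)$. By induction and inflation, $u$ defines such a homomorphism on every subquotient of $F$. We call $u$ a \textbf{determinant} if it lies in $\Det(\Z_2[F]^\times)$. We reduce this property first to elementary groups (Theorem \ref{Thm_Induction}), and then to a condition in Tate cohomology (Proposition \ref{Prop_Central}).

\begin{thm}\label{Thm_Induction}
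Suppose $u$ is a determinant on $(N/N_0)\times P$ whenever $N\times P\le F$ is nilpotent, $N$ has odd order, $P$ is a 2-group, and $N/N_0$ is cyclic. Then $u$ is a determinant.
\end{thm}

\begin{proof}
Let $O$ be obtained from $\Z_2$ by adjoining the roots of unity of odd order dividing $|F|$. For a nilpotent subgroup $E=N\times P$, we have
\[
O[E]=\prod_\xi M_{\xi(1)}(O[P]),
\]
where $\xi$ runs over the irreducible characters of $N$. Each $\xi$ is induced from a linear character $\psi$ of a subgroup $N_1$. By the hypothesis for $(N_1/\Ker\psi)\times P$, the function $\chi\mapsto u(\Ind_E^F(\xi\otimes\chi))$ on $\Ch(P)$ lies in $\Det(O[P]^\times)$. Hence $u\circ\Ind_E^F=\Det(y_E)$ for some $y_E\in O[E]^\times$.

By the Witt--Berman theorem \cite[\S12.6]{Se}, we can write $1=\sum_E\Ind_E^F\vartheta_E$, with $\vartheta_E$ a virtual character realized over $O[\frac12]$. Here each $E$ is hyperelementary. More precisely, it is the semidirect product of a cyclic group of order prime to some prime $\ell$ with an $\ell$-group, acting through the Galois group of the $|F|$-th roots of unity over $O[\frac12]$. That Galois group is a 2-group, and it fixes the roots of odd order. So the action is trivial, and $E$ is nilpotent. By the projection formula,
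\[
u(\chi)=\prod_E\Det(y_E)(\vartheta_E\cdot\chi|_E).
\]

If $\rho:E\to GL_m(O)$ has character $\vartheta$, then $\chi\mapsto\Det(y_E)(\vartheta\cdot\chi|_E)$ is $\Det$ of the image of $y_E$ under the ring map
\[
O[E]\longrightarrow M_m(O[F]);\qquad h\longmapsto\rho(h)h .
\]
Since $O[F]$ is semilocal, we obtain $u\in\Det(O[F]^\times)$. Now apply (T6).
\end{proof}

For an abelian subgroup $A$, define $u_A\in\Q_2[A]^\times$ by $\eta(u_A)=u(\Ind\eta)$.

\begin{prop}\label{Prop_Central}
Let $F=C\times P$, with $C$ cyclic of odd order and $P$ a nonabelian 2-group. Let $z\in[F,F]$ be a central involution. Suppose that:
\begin{enumerate}
\item $u=1$ on $\Ch(F/\langle z\rangle)$;
\item $u$ is a determinant on every proper subgroup containing the center $Z(F)$, and on every quotient $F/N$ with $1\ne N\le[F,F]$;
\item $u_A\in1+\tr\Z_2[A]$ for every abelian normal subgroup $A\ge Z(F)$.
\end{enumerate}
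Then $u$ is a determinant.
\end{prop}

\begin{proof}
The ring $\Z_2[F]$ is a product of rings $O[P]$, with $O=\Z_2[\psi]$ for a character $\psi$ of $C$. Fix one factor, and write $u$ also for $\chi\mapsto u(\psi\otimes\chi)$. Define
\[
x=\sum x_h[h]:=\log u\in O[\tfrac12][\Conj P]
\]
as in (T5). For $U\le P$, let $x^U$ be the logarithm of $u\circ\Ind_U^P$. The coefficient of the class of $h\in U$ in $x^U$ is $[C_P(h):C_U(h)]\,x_h$. If $z\in U$, then $x^U$ has image zero on $U/\langle z\rangle$, by (1). Since $\Phi$ factors through this quotient, $\Phi x^U=0$.

We show that $x$ is integral. If $h$ is not central, choose $U\ge C_P(h)$ of index two. Then $x^U=(1-\Phi/2)x^U$ is integral by (2) and (T5), so $x_h\in O$. For central elements, put $m:=[P:Z(P)]\ge4$. By (3), the element $u_{Z(P)}$ lies in $1+mO[Z(P)]$. So its logarithm $\sum_{h\in Z(P)}mx_hh$ is divisible by $m$, as required.

By (1) and (T5), there is $y\in O[P]^\times$ with
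\[
(1-\Phi/2)\log\Det y=x=(1-\Phi/2)x .
\]
Two distinct powers of $\Phi$ coincide, so $1-\Phi/2$ is injective. Hence $w:=u/\Det y$ has finite order. On $P/\langle z\rangle$ it is a torsion determinant. By (T5), we may adjust $y$ so that $w=1$ there. Doing this in every factor, we obtain $y\in\Z_2[F]^\times$ with $y_F=1$.

It remains to prove, in each factor, that $w(\chi)=1$ for every nonlinear irreducible $\chi$. Write $\chi=\Ind_U^P\vartheta$, where $U\ge Z(P)$ has index two. On $U$, the function $w$ is a torsion determinant that is trivial on $U/\langle z\rangle$. So it equals $\Det(z^i)$ for some $i$. There are three cases.

If $\vartheta(1)>1$, then $z$ acts by $\pm1$ on a space of even dimension, and $w(\chi)=1$.

If $\vartheta$ is linear and $[U,U]\ne1$, then $\chi$ factors through $P/[U,U]$. There $w$ is a torsion determinant, by (2), and is trivial on linear characters. So it is trivial, by (T5).

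If $U$ is abelian, put $A:=C\times U$. Then $y_A\equiv\ver(y_F)=1$ modulo traces, by Lemma \ref{Lem_Wall}(1). With (3), this gives $z^i-1\in\tr O[U]$. The coefficient of the identity in a trace is even. Hence $z^i=1$.
\end{proof}

\section{Auxiliary primes}\label{Sec_Primes}

In this section, we construct tame deformations of a character of $G$ (Proposition \ref{Prop_Primes}). We then show that they make the presentation matrix generic to first order (Corollary \ref{Cor_Versal}).

Let $R$ be the ring of integers of a local field $\kk$ of residue characteristic 2. Let $\beta:G\to R^\times$ be a continuous character, and assume $\gamma$ is chosen with $\beta(\gamma)\ne1$.

\begin{defn}
We call $\beta$ \textbf{singular} if it is the product of a character $\psi:G\to\overline\F_2^{\,\times}$ with the projection to $\Gal(K_\infty/K)$, and $R=\F_2(\psi)[[\Gal(K_\infty/K)]]$. We call $\beta$ \textbf{regular} if $\kk$ has characteristic zero, $\beta$ is nontrivial on $\Gal(L/K_\infty)$, and $\beta\ne\cN$ on the decomposition group of each $v\in S$.
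\end{defn}

A singular $\beta$ also differs from $\cN$, viewed in $R^\times$, on the decomposition group of every finite prime. Assume from now on that $\beta$ is singular or regular.

We also assume $\Pic\cO_{K,S}=0$. This can be arranged without losing regularity. Indeed, by Chebotarev's theorem the primes with $\beta(\varphi_q)\ne Nq$ generate the class group, because the complement of a proper subgroup generates a group.

Let $a_1,\dots,a_r$ be a basis of $\Hom_{\La(G)}(W,R(\beta))$, regarded as cocycles. Put $s:=r^2$ and $\Delta_n:=(\Z/2^n)^s$. Write $R_m:=R/2^m$ for $m\ge1$, so that $R_m=R$ in the singular case.

\begin{prop}\label{Prop_Primes}
There is a nonzero $D\in R$ with the following property. For every $n\ge1$, there are a set $\Sigma_n$ of $2s$ finite primes outside $S$ and a homomorphism
\[
(\kappa_1,\dots,\kappa_s):\Pi_{S\cup\Sigma_n}\longrightarrow\Delta_n
\]
satisfying the conditions below.
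\begin{enumerate}
\item It is trivial on the decomposition groups at $S$, and the images of the inertia groups at $\Sigma_n$ generate $\Delta_n$.
\item Let $1\le m\le n$, and let $\kappa=\sum t_j\kappa_j$ with $t_j\in R_m$. Let $\Pi_{S\cup\Sigma_n}$ act on $R_m[\eps]/(\eps^2)$ through $\beta(1+\eps\kappa)$. If the reduction of every $a_i$ lifts to a cocycle with values in this module, then $Dt_j=0$ for all $j$.
\item In the regular case, $Nq-\beta(\varphi_q)\equiv\delta\pmod{2^n}$ for all $q\in\Sigma_n$, where $\delta\ne0$ is independent of $n$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: dual classes.} Let $M$ be a finite quotient of $R(\beta)$, with Cartier dual $M^*$. Then $H^1(\Pi,M)$ is the Selmer group with no condition at $S$ and the zero condition at $\infty$. The dual Selmer group consists of the classes in $H^1(\tPi,M^*)$ that vanish at $S$. By the Greenberg--Wiles formula \cite[(8.7.9)]{NSW} and the local Euler characteristic formula, the ratio of their orders is
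\[
\frac{|H^0(K,M)|}{|H^0(K,M^*)|}\prod_{v\in S}|H^0(K_v,M^*)| .
\]
Here the factor $|M|^d$ from the primes above 2 has cancelled the factor $|M|^{-d}$ from the real places. All the displayed terms are bounded independently of $M$. Since $\beta(\gamma)\neq 1$, the module $H^1(\Pi,R(\beta))$ has rank $r$. Hence there are cocycles
\[
b_1,\dots,b_r:\tPi\longrightarrow R(\cN\beta^{-1})
\]
whose classes are linearly independent and vanish at every $v\in S$.

Let $\Pi_0\le\tPi$ be the common kernel of $\beta$ and of $\cN:\tPi\to\Z_2^\times$. The $\kk$-valued characters $1$, $\beta$ and $\cN\beta^{-1}$ are distinct. In the regular case, this is because $\beta$ is even and nontrivial, while $\cN$ is odd. Since $\tPi/\Pi_0$ is abelian, restriction to $\Pi_0$ is injective on $H^1$ with coefficients in $\kk(\beta)$ or $\kk(\cN\beta^{-1})$. The two images lie in different eigenspaces for conjugation. So the $2r$ homomorphisms $a_i,b_l:\Pi_0\to\kk$ are linearly independent, and their joint image spans $\kk^{2r}$. By bilinearity, there are $h_j,h'_j\in\Pi_0$ such that the matrices
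\[
\mathbf m_j:=\big(b_l(h_j)a_i(h_j')-b_l(h_j')a_i(h_j)\big)_{i,l}\qquad(1\le j\le s)
\]
form a basis of $M_r(\kk)$. Put $w_j:=[h_j,h_j']$.

\emph{Step 2: choice of primes.} Fix $n$ and a generator of $\mu_{2^n}$, and use it to identify the group $R_n(1)$ with $R_n$. The class $b_l\cup a_i\in H^2(\tPi,R_n(1))$ vanishes at $S$ and at $\infty$. The group $R_n$ is a product of finite cyclic groups, and $\Pic\cO_{K,S}=0$. So the class vanishes, by the Hasse principle for the Brauer group. Hence there are continuous cochains $c_{il}:\tPi\to R_n$ such that
\[
\rho_{il}:=\begin{pmatrix}\cN&b_l\beta&c_{il}\\0&\beta&a_i\\0&0&1\end{pmatrix}
\]
is a homomorphism. The matrix $\rho_{il}(w_j)$ differs from the identity only in its corner entry, which is $(\mathbf m_j)_{il}$.

Choose $\sigma\in\tPi$ fixing $\mu_{2^n}$, with $\delta:=(\cN-\beta)(\sigma)\ne0$ in $R$. In the regular case, take $\sigma$ independent of $n$, with $\cN(\sigma)=1$. This is possible because $\beta$ is even and nontrivial over $K_\infty$.

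By Chebotarev's theorem, choose distinct primes $q_j,q_j'$ with Frobenius elements $\varphi_{q_j}$ close to $\sigma$ and $\varphi_{q'_j}$ close to $\sigma w_j$. Let $\Sigma_n$ be the set of these primes. We require that they all act as $\sigma$ does on $\mu_{2^n}$ and on the $2^n$-th roots of the $S$-units; note that $w_j$ acts trivially there. In the regular case, we also require that each $\rho_{il}$ take the same value on $\varphi_{q_j}$ as on $\sigma$, and on $\varphi_{q_j'}$ as on $\sigma w_j$. This gives Part (3). The closeness needed in the singular case is specified in Step 3.

The $2^n$-th power residue symbols at $q_j$ and $q_j'$ agree on $\cO_{K,S}^\times$. Their quotient is therefore a character of the $S$-ray class group
\[
\big((\cO_K/q_j)^\times\times(\cO_K/q_j')^\times\big)/\cO_{K,S}^\times .
\]
Class field theory gives a character $\kappa_j$ with values in $\Z/2^n$, split at $S$ and $\infty$, and ramified only at $q_j$ and $q_j'$. Let $\tau_q$ be a generator of tame inertia at $q$ corresponding to the fixed generator of $\mu_{2^n}$. Up to an overall sign, we have $\kappa_j(\tau_{q_j'})=1$ and $\kappa_j(\tau_{q_j})=-1$. This gives Part (1).

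\emph{Step 3: reciprocity.} Fix $i$ and $l$, and drop them from the notation. Suppose $a+\eps a'$ is a lift as in Part (2). This means
\[
a'(hh')=a'(h)+\beta(h)a'(h')+\kappa(h)\beta(h)a(h').
\]
The upper left block of $\rho$ defines an extension
\[
0\longrightarrow R_m(1)\longrightarrow E\longrightarrow R_m(\beta)\longrightarrow0,
\]
and the column $\tilde a:=(c,a)$ is a cocycle with values in $E$. By the equation for $a'$, the 2-cocycle
\[
\omega:=\kappa\cup\tilde a+\mathrm d(0,a')
\]
takes its values in $R_m(1)$. So its local invariants sum to zero.

At a real place, both $\kappa$ and $a'$ vanish, hence so does $\omega$. At $v\in S$, the character $\kappa$ vanishes and $E$ splits, so $\omega$ is a coboundary. At finite primes outside $S\cup\Sigma_n$, it is unramified. Thus only the primes $q\in\Sigma_n$ contribute.

At such a prime $E$ is unramified. So $\varphi_q-\beta(\varphi_q)$ is a map $E\to R_m(1)$ of local Galois modules. It restricts to multiplication by $(\cN-\beta)(\varphi_q)$ on $R_m(1)$. It sends $\tilde a$ to an unramified cocycle with value $\nu(\varphi_q)$ at Frobenius, where
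\[
\nu:=(\cN-\beta)c+b\beta a .
\]
Apply this map to $\omega$. The formula for the tame local pairing gives
\[
(\cN-\beta)(\varphi_q)\cdot\operatorname{inv}_q(\omega)=\pm\,\kappa(\tau_q)\,\nu(\varphi_q),
\]
with a sign independent of $q$. Observe that $\nu(\sigma w_j)-\nu(\sigma)=\delta\,(\mathbf m_j)_{il}$.

In the regular case, summing over $q$ gives $\delta\sum_jt_j\mathbf m_j=0$ over $R_m$. We take $D$ to be $\delta$ times the determinant of the basis $(\mathbf m_j)$.

In the singular case, $R_m=R$ is a domain. The matrix function $\mathbf n:=(\nu_{il}/(\cN-\beta))_{i,l}$ is continuous near $\sigma$ and near each $\sigma w_j$. We choose the Frobenius elements so close to these points that the matrices $\mathbf n(\varphi_{q_j'})-\mathbf n(\varphi_{q_j})$, which approximate the $\mathbf m_j$, still form a basis. Reciprocity says that their linear combination with coefficients $t_j$ is zero. So all $t_j$ vanish, and we take $D=1$.
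\end{proof}

Let $L_n$ be the compositum of $L$ with the field cut out by the $\kappa_j$. By Part (1), it is admissible with group $G_n=G\times\Delta_n$. Identify the standard generators of $\Delta_n$ with $1+x_1,\dots,1+x_s$, so that
\[
\La(G_n)=\La(G)[[x]]/J_n,\qquad J_n:=\big((1+x_j)^{2^n}-1\big)_j\subseteq(2,x)^n .
\]
Regard $\gamma$ as an element of $G\times1$, and lift $g$ to an element of $\Pi_{S\cup\Sigma_n}$ killed by the $\kappa_j$. Let $W_n$ be the resulting module for $L_n/K$ and $S\cup\Sigma_n$. Then $W_n/(x)=W_{S\cup\Sigma_n}$. By Lemma \ref{Lem_Presentation} and Nakayama's lemma, $W_n$ has a presentation matrix $f_n$ of size $e+2s$. We lift $f_n$ to $\La(G)[[x]]$.

\begin{defn}
A square matrix $h=h_0+\sum x_jh_j+\cdots$ over $\kk[[x]]$ is \textbf{versal} if $h_0$ has corank $r$ and the $h_j$ induce a basis of $\Hom(\Ker h_0,\Cok h_0)$.
\end{defn}

A versal matrix is equivalent to the block sum of an identity matrix and an $r\times r$ matrix whose entries form a system of coordinates. In particular, its determinant vanishes to order exactly $r$ at the origin.

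\begin{cor}\label{Cor_Versal}
If $\beta$ is singular, then $\beta(f_n)$ is versal for all $n$. If $\beta$ is regular, then $\beta(f_\infty)$ is versal for every limit point $f_\infty$ of the sequence $(f_n)$ of matrices over the compact ring $\La(G)[[x]]$.
\end{cor}

\begin{proof}
By Lemma \ref{Lem_Presentation}(3), there is an exact sequence
\[
\bigoplus_{q\in\Sigma_n}R/(\beta(\varphi_q)-Nq)\longrightarrow R\otimes W_{S\cup\Sigma_n}\longrightarrow R\otimes W_S\longrightarrow0 .
\]
In the singular case, the constant term of $\beta(f_n)$ therefore has corank $r$. In the regular case, the middle module has rank $r$ and torsion of bounded length for $n$ large, by Proposition \ref{Prop_Primes}(3). So the constant term of $\beta(f_\infty)$ has corank $r$.

Let $h$ be the matrix in question. Suppose $\sum t_jh_j$ induces the zero map, with $t_j\in R$. Let $\alpha_{i,n}\in R^{e+2s}$ be the vector corresponding to $a_i$ under Lemma \ref{Lem_Presentation}(2). Put $\alpha_i:=\alpha_{i,n}$ in the singular case. In the regular case, pass to a subsequence along which $f_n\to f_\infty$ and $\alpha_{i,n}\to\alpha_i$. After scaling $(t_j)$ by a nonzero element of $R$, there are integral vectors $\alpha_i'$ with
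\[
h_0\alpha_i'+\sum_jt_jh_j\alpha_i=0 .
\]
Substitute $x_j=\eps t_j$. In the singular case, $\alpha_i+\eps\alpha_i'$ is killed by $\beta(f_n)$, so it defines a lift of $a_i$. In the regular case, $\alpha_{i,n}+\eps\alpha'_i$ defines a lift modulo $2^m$, for each $m$ and all large $n$ in the subsequence. In both cases Proposition \ref{Prop_Primes}(2) gives $t_j=0$ for all $j$.
\end{proof}

\section{Basic reductions for abelian groups}\label{Sec_Abelian}

In this section, we prove the following case of the main theorem by three reductions: to a generic matrix, to regular characters, and to the class number formula.

\begin{thm}\label{Thm_Abelian}
The defect is trivial if $G$ is abelian.
\end{thm}

Assume $G$ is abelian, and write $\La=\La(G)$. Put $\zeta:=(1-\gamma)\lambda_G\in\La$. The defect is the class of
\[
u=\zeta/\det f\quad\text{in}\quad\cQ(G)^\times/\La^\times .
\]

\subsection{Generic reduction}

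\begin{lem}\label{Lem_Annihilation}
For each $v\in S$, let $g_v$ be an element of a decomposition group at $v$ in $\Gal(\overline K/K)$. Then $W$ is annihilated by
\[
2^{d+1}\zeta\cdot(1-\gamma)\prod_{v\in S}(g_v-\cN(g_v)).
\]
\end{lem}

\begin{proof}
Let $H_\infty:=L(\sqrt{-1})$. It is an abelian CM extension of $K$ containing $\mu_{2^\infty}$. Kummer theory embeds $\Hom(X,\mu_{2^\infty})$ in $H_\infty^\times\otimes\Q_2/\Z_2$. An element of the image comes from some $\xi\in H^\times\otimes\Q_2/\Z_2$, where $H\subset H_\infty$ is a finite CM extension of $K$. We may assume that complex conjugation $j$ acts on $\xi$ by $-1$, and that the divisor of $\xi$ is supported above $S$.

Then $\xi':=\prod_v(g_v-1)\xi$ has trivial divisor. The group of elements with trivial divisor is an extension of the 2-part of the class group of $H$ by $\cO_H^\times\otimes\Q_2/\Z_2$. The class group part is killed by $(\cN(\tilde\gamma)-\tilde\gamma)\theta$, by (T4), where $\tilde\gamma$ lifts $\gamma$. The unit part is killed by $1-j$, since a unit divided by its conjugate is a root of unity. Hence
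\[
2(\cN(\tilde\gamma)-\tilde\gamma)\,\theta\prod_v(g_v-1)\cdot\xi=0 .
\]
These operators are compatible as $H$ grows. By duality, $X$ is killed by the image of their limit under the ring map $h\mapsto\cN(h)h^{-1}$ to $\La$. Evaluating at the characters $\chi\cN$ of (T2), we find that $(\cN(\tilde\gamma)-\tilde\gamma)\theta$ has image $2^d\cN(\tilde\gamma)(1-\gamma^{-1})\lambda_G$. This is a unit times $2^d\zeta$. Finally, $1-\gamma$ kills $W/X$.
\end{proof}

\begin{lem}\label{Lem_Generic}
Let $\cO$ be a complete noetherian local ring with residue field $\kk$, in which 2 is not a zero divisor. Let $\fM$ be the maximal ideal of $\cO[[x]]$. There is a constant $c$ with the following property. Suppose $h$ is a square matrix over $\cO[[x]]$ with versal reduction, and $y\in\cO[[x]]$. If $n\ge c$ and $2^{d+1}y$ annihilates $\Cok h/\fM^n\Cok h$, then $y\in(\det h)+\fM^{n-c}$.
\end{lem}

\begin{proof}
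There is nothing to prove if $r=0$. Otherwise, row and column operations reduce $h$ to an $r\times r$ matrix with entries in $\fM$. By versality, these entries and the maximal ideal of $\cO$ generate $\fM$. After an $\cO$-automorphism of $\cO[[x]]$, we may therefore assume that $h$ is the matrix of the variables.

Let $h'$ be a minor of size $r-1$. In $\kk[[x]]$, the element $\det h$ is prime and does not divide $h'$. So $\cO[[x]]/(\det h)$ is flat over $\cO$, and $h'$ is not a zero divisor on it \cite[Theorem 22.5 and its corollary]{Ma}. Thus multiplication by $2^{d+1}h'$ is injective on this ring. By Cramer's rule, $2^{d+1}h'y\in(\det h)+\fM^n$. The Artin--Rees lemma now provides $c$.
\end{proof}

\begin{prop}\label{Prop_Local}
Let $\fp$ be the kernel of $\beta:\La\to R$, where $\beta$ is singular or regular. Then $u\in\La_\fp$.
\end{prop}

\begin{proof}
We may take $\kk$ to be the residue field of $\fp$. By Lemma \ref{Lem_Defect}, we may choose $S$ and $\gamma$ as in Section \ref{Sec_Primes}. Let $\cO$ be the completion of $\La_\fp$. By faithful flatness, it suffices to show $\zeta\in(\det f)\cO$.

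Let $\zeta_n\in\La[[x]]$ lift the element $\zeta$ attached to $L_n/K$ and $S\cup\Sigma_n$. Then
\[
\zeta_n(0)=\zeta E_n\quad\text{and}\quad\det f_n(0)\in(\det f),\qquad\text{where }E_n:=\prod_{q\in\Sigma_n}(1-\varphi_q/Nq).
\]
Apply Lemma \ref{Lem_Annihilation} to $L_n/K$. For $v\in S$, choose $g_v$ independently of $n$, with $\beta(g_v)\ne\cN(g_v)$. For $q\in\Sigma_n$, let $g_q$ be a Frobenius lift. We obtain matrices $k_n$ over $\La[[x]]$ with
\[
2^{d+1}\zeta_nE'_n\cdot1\equiv k_nf_n\pmod{J_n},
\]
where $E_n'$ lifts $(1-\gamma)\prod_{v\in S\cup\Sigma_n}(g_v-\cN(g_v))$.

Suppose $\beta$ is singular. Then $E_n$ and $E'_n$ are units of $\cO[[x]]$, and $J_n\subseteq\fM^n$. By Corollary \ref{Cor_Versal} and Lemma \ref{Lem_Generic}, we have $\zeta_n\in(\det f_n)+\fM^{n-c}$. Setting $x=0$ gives $\zeta\in(\det f)\cO+\fp^{n-c}\cO$ for all large $n$. Krull's intersection theorem concludes this case.

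Suppose $\beta$ is regular. Pass to a subsequence along which $f_n,k_n,\zeta_n,E_n,E'_n$ all converge. In the limit, the congruence becomes an equality. By Proposition \ref{Prop_Primes}(3), the limits $E_\infty$ and $E'_\infty$ are units of $\cO[[x]]$. By Corollary \ref{Cor_Versal} and Lemma \ref{Lem_Generic}, applied for every $n$, we have $\zeta_\infty\in(\det f_\infty)\cO[[x]]$. Now set $x=0$.
\end{proof}

\subsection{Regular reduction}

The characters that are not regular include the powers of $\cN$ needed for Corollary \ref{Cor_BT}. We reach them by congruences.

\begin{prop}\label{Prop_Integral}
We have $u\in\La$.
\end{prop}

\begin{proof}
The maximal ideals of $\La_\bullet(G)$ are the kernels of the singular characters. So $u\in\La_\bullet(G)$, by Proposition \ref{Prop_Local}. The same holds for every abelian admissible extension of $K$.

Let $m$ be large. Choose a prime number $\ell\equiv1\pmod{2^{m+1}}$, unramified in $L/\Q$, such that 2 is not a fourth power modulo $\ell$. This is possible because $\sqrt[4]2$ lies in no cyclotomic field. Let $L'$ be the compositum of $L$ with the real subfield of degree $2^m$ in $\Q(\mu_\ell)$. Then $\Gal(L'/K)=G\times\Delta$, with $\Delta=\langle t\rangle$ of order $2^m$. Let $u'$ represent the defect of $L'/K$, chosen with image $u$ under $t\mapsto1$.

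The residue fields of $L$ above 2 are finite, and the Frobenius of 2 generates a subgroup of $\Delta$ containing $t^2$. So there is a constant $c$, independent of $m$, such that $t^{2^c}$ lies in the decomposition group of every $v\mid2$.

Let $\beta$ be a characteristic zero character of $G\times\Delta$ with $\beta(t^{2^c})\ne\pm1$. Since $\cN=\pm1$ over $K_\infty$, we have $\beta\ne\cN$ at every $v\mid2$. Pass to the extension of $K_\infty$ cut out by $\beta$, and remove from $S$ the primes that do not ramify in it. At each remaining odd prime $\beta$ is ramified, while $\cN$ is not. So $\beta$ is regular for these data. By Lemma \ref{Lem_Defect} and Proposition \ref{Prop_Local}, the element $u'$ has no pole at $\beta$.

The ring $\La(G\times\Delta)[\frac12]$ is a product of Dedekind domains, whose maximal ideals are the kernels of the characteristic zero characters. The element $t^{2^{c+1}}-1$ is zero on the factors not covered above. Therefore
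\[
(t^{2^{c+1}}-1)u'\in\La(G\times\Delta)[\tfrac12]\cap\La_\bullet(G\times\Delta)=\La(G\times\Delta).
\]
So the image of $u'$ in $(\La_\bullet(G)/\La)[\Delta]$ is invariant under a subgroup of order $2^{m-c-1}$. Summing its coefficients, we get $u\in\La+2^{m-c-1}\La_\bullet(G)$.

Write $u=a/b$, with $a\in\La$ and $b\in\La(\Gamma_0)$ not divisible by 2. Then $a\in b\La+2^{m-c-1}\La$ for all large $m$. Hence $a\in b\La$.
\end{proof}

\subsection{Class number reduction}

We record a consequence of Lemma \ref{Lem_Presentation}(2). Let $\beta:G\to\Z_2^\times$ satisfy $\beta(\gamma)\ne1$ and $\beta(\det f)\ne0$, and put $M:=(\Q_2/\Z_2)(\beta)$. Every class in $H^1(\Pi,M)$ contains a cocycle vanishing at $g$. The coboundaries vanishing at $g$ form the group $M^\gamma/H^0(\Pi,M)$. Hence
\begin{equation}\label{Eq_Order}
\frac{\beta(\det f)}{1-\beta(\gamma)}\sim\frac{|H^1(\Pi,M)|}{|H^0(\Pi,M)|},
\end{equation}
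where $\sim$ denotes equality up to a unit of $\Z_2$. Also
\begin{equation}\label{Eq_Real}
H^1(\Pi,M)=\Ker\Big(H^1(\tPi,M)\longrightarrow\bigoplus_{v\mid\infty}H^1(K_v,M)=(\Z/2)^d\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm_Abelian}]
By Proposition \ref{Prop_Integral}, we have $u\in\La$. It is a unit if its norm to $\La(\Gamma_0)$ is a unit. So, by Lemma \ref{Lem_Defect}, we may assume $L=K_\infty$.

Choose a totally positive $a\in K$ such that no prime of $S$ splits in $H:=K(\sqrt{-a})$. Add to $S$ the primes that ramify in $H$. Let $\chi$ be the quadratic character of $H/K$. It suffices to treat the larger field $L=K_\infty(\sqrt a)$. Then $\La$ is local, and $\beta:=\chi\cN$ is a character of $G$. We must show that the 2-adic integer $\beta(u)$ is a unit.

The $S$-unit groups of $H$ and $K$ have the same rank $\varrho$. Modulo torsion, let $I$ be the index of the smaller in the larger. The image of the norm then has index $2^\varrho/I$, and this number is also the ratio of the $S$-regulators. Write $h_H,h_K$ for the $S$-class numbers. The class number formula gives
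\[
L_S(0,\chi)=\frac{2}{|\mu(H)|}\cdot\frac{2^\varrho}{I}\cdot\frac{h_H}{h_K}.
\]
In particular $\beta(\zeta)\ne0$, so $\beta(\det f)\ne0$.

The module $M=(\Q_2/\Z_2)(\beta)$ is the kernel of the norm $\Ind_H^K\mu_{2^\infty}\to\mu_{2^\infty}$. The norm is trivial on $\mu(H)$. So $|H^0(\Pi,M)|\sim|\mu(H)|$, and $|H^1(\tPi,M)|$ is twice the order of the kernel of
\[
H^1(\cO_{H,S},\mu_{2^\infty})\longrightarrow H^1(\cO_{K,S},\mu_{2^\infty}).
\]
By Kummer theory, each of these groups is an extension of the 2-part of the $S$-class group by the $S$-units tensored with $\Q_2/\Z_2$. On the unit parts the map is onto, with kernel of order $2^\varrho/I$. On the class groups it is onto, because $H/K$ is ramified at $\infty$. Therefore
\[
|H^1(\tPi,M)|/|H^0(\Pi,M)|\sim L_S(0,\chi).
\]
By \eqref{Eq_Order} and \eqref{Eq_Real}, the valuation of $\beta(\det f)$ is at least that of $(1-\beta(\gamma))2^{-d}L_S(0,\chi)=\beta(\zeta)$. Hence $\beta(u)$ is a unit.
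\end{proof}

\section{Arbitrary Galois groups}\label{Sec_General}

In this section, we pass to finite quotients (Lemma \ref{Lem_Finite}), remove the obstruction in Tate cohomology (Proposition \ref{Prop_Tate}), and complete the proof of Theorem \ref{Thm_Main}.

Let $u$ represent the defect of $L/K$. For open $U\le G$, put $u_U:=\lambda_U(1-\gamma)_U/f_U$. By Theorem \ref{Thm_Abelian} and Lemma \ref{Lem_Defect}, we have $u_U\in\La(U^\ab)^\times$. By Brauer induction, every $u(\chi)$ is then a unit of $\overline\Z_2\otimes\La(\Gamma)$. Let $\bar u(\chi)\in\overline\Z_2^{\,\times}$ be its augmentation. The function $\bar u$ is Galois equivariant, since $\bar u(\Ind\eta)=\eta(u_U)$ for linear $\eta$.

\begin{lem}\label{Lem_Finite}
The defect is trivial if and only if $\bar u$ is a determinant on $G/\Gamma_0$ for every central open subgroup $\Gamma_0\cong\Z_2$.
\end{lem}

\begin{proof}
Necessity is clear. Conversely, by compactness there is $y\in\La(G)^\times$ such that $u(\chi)$ and $\Det(y)(\chi)$ have the same augmentation for all $\chi$. Twisting $\chi$ by the characters of finite order of $\Gamma$, we see that these two power series agree at all such characters. So they are equal.
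\end{proof}

\begin{lem}\label{Lem_Cancel}
Let $B$ be an artinian local ring of length $l$, and let $v,h\in B[[x]]$. Suppose the reduction of $h$ vanishes to order exactly $k$ at the origin. If $vh\in(x)^{lk+1}$, then $v(0)=0$.
\end{lem}

\begin{proof}
Choose a composition series $B=I_0\supset\dots\supset I_l=0$. We show by induction that $v\in(x)^{(l-i)k+1}+I_i[[x]]$. Given this for $i$, let $v'\in I_i[[x]]$ be the second summand. Then $v'h\in(x)^{(l-i)k+1}$. Orders of vanishing add in $(I_i/I_{i+1})[[x]]$, which is a power series ring over the residue field. This gives the assertion for $i+1$. The case $i=l$ is the lemma.
\end{proof}

Call $G$ \textbf{elementary} if it is the product of a finite cyclic group of odd order and a pro-2 group. Its \textbf{complexity} is the integer $|[G,G]|\cdot[G:Z(G)]$. This is unchanged by taking the product with a finite abelian 2-group. It decreases on passing to a proper subgroup containing $Z(G)$, or to the quotient by a nontrivial normal subgroup contained in $[G,G]$.

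\begin{prop}\label{Prop_Tate}
Let $G$ be elementary and nonabelian. Assume Theorem \ref{Thm_Main} holds for all admissible extensions whose groups are elementary of smaller complexity. Let $z\in[G,G]$ be a central involution. Then the defect has a representative $u$ that is trivial on $\Ch(G/\langle z\rangle)$. For every abelian normal subgroup $A\ge Z(G)$, this representative satisfies
\[
u_A=1\quad\text{in}\quad\widehat H^0(G/A;\La(A)).
\]
\end{prop}

\begin{proof}
The representative exists by the hypothesis, since units lift from $\La(G/\langle z\rangle)$. Enlarge $S$ so that $\Pic\cO_{K,S}=0$, and take $\gamma$ central.

Since $\Gamma_0\cap[G,G]=1$, there is a set of representatives for $A/\Gamma_0$ that is stable under conjugation. So $\widehat H^0(G/A;\La(A))$ is a direct sum of modules $\La(\Gamma_0)/2^i$. It therefore embeds in the artinian ring
\[
B:=\widehat H^0(G/A;\La_\bullet(A)).
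\]
Every maximal ideal of $B$ is the kernel of the map induced by a singular character $\beta$ of $G$. Fix $\beta$, and let $B_\beta$ be the corresponding local factor, of length $l$. It suffices to show that $u_A=1$ in $B_\beta$.

Apply Section \ref{Sec_Primes} to $\beta$, and put $k:=r[G:A]$. Since 2 is nilpotent in $B$, we can choose $n$ so large that $J_n\subseteq(x)^{lk+1}$ in $B_\beta[[x]]$. Write $U_n:=U\times\Delta_n$ for $U\le G$.

The group $G_n/\langle z\rangle$ has smaller complexity than $G$. So the defect of $L_n/K$ has a representative $u'$ that is trivial on $\Ch(G_n/\langle z\rangle)$. By Lemma \ref{Lem_Defect}, its restriction to $\Ch(G)$ is $u\Det(y)$ for some $y\in\La(G)^\times$, and $\Det(y)$ is trivial on $\Ch(G/\langle z\rangle)$. View $y$ in $\La(G_n)$, and divide $u'$ by its determinant. Then $u'$ is still trivial on $\Ch(G_n/\langle z\rangle)$, and $u'_{A_n}$ specializes to $u_A$ at $x=0$. Choose the presentation matrix $f_n$ so that
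\[
\lambda_{U_n}=u'_{U_n}\cdot(f_n)_{U_n}/(1-\gamma)^{[G:U]}\qquad(A\le U\le G).
\]

If $U\ne A$, then the transfer $U_n^\ab\to A_n$ sends $z$ to $z^{[U:A]}=1$. So it sends $u'_{U_n}$ to 1. Subtract the congruence of Lemma \ref{Lem_Wall}(2) from that of (T3). Every term with $U\ne A$ cancels, and $1-\gamma$ is a unit of $B$. We obtain
\[
(u'_{A_n}-1)\cdot(f_n)_{A_n}=0\quad\text{in}\quad\widehat H^0(G/A;\La_\bullet(A_n))=B[\Delta_n].
\]

As a right $G_n$-module, $R[\Delta_n]\otimes_{\La(A_n)}\La(G_n)$ is the tensor product of the rank one module defined by $\beta$ with $\F_2[G/A]$. Since $G/A$ is a 2-group, it has a filtration by $[G:A]$ copies of that rank one module. Hence
\[
\beta\big((f_n)_{A_n}\big)=\big(\det\beta(f_n)\big)^{[G:A]} .
\]
By Corollary \ref{Cor_Versal}, this vanishes to order exactly $k$ at the origin. Lemma \ref{Lem_Cancel} now gives $u_A=1$ in $B_\beta$.
\end{proof}

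\begin{proof}[Proof of Theorem \ref{Thm_Main}]
First suppose $G$ is elementary. We induct on its complexity, over all base fields at once. The abelian case is Theorem \ref{Thm_Abelian}. Otherwise $[G,G]$ is a nontrivial finite normal subgroup of the pro-2 factor, so it contains a central involution $z$. Choose $u$ as in Proposition \ref{Prop_Tate}.

Let $F:=G/\Gamma_0$ be as in Lemma \ref{Lem_Finite}. Since $\Gamma_0\cap[G,G]=1$, two elements of $G$ commute if and only if their images in $F$ do. Thus $Z(F)=Z(G)/\Gamma_0$, abelian subgroups of $F$ have abelian preimages, and $[G,G]$ maps isomorphically to $[F,F]$. So $\bar u$ satisfies the hypotheses of Proposition \ref{Prop_Central}. The first holds by the choice of $u$, the second by induction, and the third by Proposition \ref{Prop_Tate}. By Lemma \ref{Lem_Finite}, the defect is trivial.

Now let $G$ be arbitrary, and again put $F:=G/\Gamma_0$. The preimage in $G$ of a nilpotent subgroup $N\times P$, as in Theorem \ref{Thm_Induction}, is the product of $N$ with a pro-2 group. So each group $(N/N_0)\times P$ is a quotient of the Galois group of an elementary admissible subextension. By the first case and Lemma \ref{Lem_Defect}, the function $\bar u$ is a determinant on it. Theorem \ref{Thm_Induction} shows that $\bar u$ is a determinant on $F$. We conclude by Lemmas \ref{Lem_Finite} and \ref{Lem_Defect}.
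\end{proof}

\section{On zeta values}\label{Sec_Zeta}

It remains to specialize at the even powers of the cyclotomic character. The only point to check is that the real places restore the factor $2^d$.

\begin{proof}[Proof of Corollary \ref{Cor_BT}]
The odd parts of both formulas follow from \cite{Wi1} and the norm residue theorem; see \cite[Chapter VI, \S8]{We}. For the 2-parts, let $L=K_\infty$, and let $S$ be the set of primes above 2. Let $k\ge2$ be even, and put $M:=(\Q_2/\Z_2)(k)$.

The Euler factors at $S$ are odd integers, and $\zeta_K(1-k)\ne0$. So Theorem \ref{Thm_Abelian} and \eqref{Eq_Order} give
\[
2^{-d}\zeta_K(1-k)\sim|H^1(\Pi,M)|/|H^0(\Pi,M)| .
\]
In particular, $H^1(\tPi,M)$ is finite, by \eqref{Eq_Real}. Hence $H^1(\tPi,\Q_2(k))=0$, and then $H^2(\tPi,\Q_2(k))=0$ by the global Euler characteristic formula. Therefore
\[
H^i(\tPi,M)\cong H^{i+1}(\tPi,\Z_2(k))\qquad(i=0,1).
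\]

Under this isomorphism, the map in \eqref{Eq_Real} is the composite
\[
H^2(\tPi,\Z_2(k))\longrightarrow H^2(\tPi,\Z/2)\longrightarrow\bigoplus_{v\mid\infty}\operatorname{Br}(\R).
\]
The first map is onto, because $H^3(\tPi,\Z_2(k))=\bigoplus_{v\mid\infty}H^3(\R,\Z_2)=0$. The second is onto by the description of the Brauer group of $K$, because $S$ is nonempty. Thus $|H^1(\tPi,M)|=2^d|H^1(\Pi,M)|$, and
\[
\zeta_K(1-k)\sim\frac{|H^2(\cO_K[\frac12],\Z_2(k))|}{|H^1(\cO_K[\frac12],\Z_2(k))|}.
\]

For $k=2$, the numerator is the 2-part of $|K_2(\cO_K)|$, by Tate \cite{Ta}, and the denominator is the 2-part of $w_2(K)$. For every even $k$, the quotient is the 2-part of $2^d|K_{2k-2}(\cO_K)|/|K_{2k-1}(\cO_K)|$, by Rognes--Weibel \cite[Theorem 0.1]{RogW}.
\end{proof}

\end{document}
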